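\documentclass[reqno,12pt]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{microtype}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\struct}[1]{\mathfrak{#1}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\QCSP}{\mathrm{QCSP}}
\newcommand{\AEQ}{\forall\exists\mathrm{QCSP}}
\newcommand{\Base}{\mathrm{Base}}
\newcommand{\PO}{\mathrm{P}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\coNP}{\mathrm{coNP}}
\newcommand{\DP}{\mathrm{DP}}
\newcommand{\PSPACE}{\mathrm{PSPACE}}
\newcommand{\PiTwo}{\Pi_2^{\mathrm{P}}}
\newcommand{\ThTwo}{\Theta_2^{\mathrm{P}}}
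\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Goal}{\mathsf{Goal}}
\newcommand{\Start}{\mathsf{Start}}
\newcommand{\Walk}{\mathsf{Walk}}
\newcommand{\Offer}{\mathsf{Offer}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\Pay}{\mathsf{Pay}}
\newcommand{\Tiled}{\mathrm{Tiled}}
\newcommand{\idle}{\mathsf{idle}}

\begin{document}

\title[Ladner's theorem and undecidability for QCSPs]{Ladner's theorem and undecidability for finite-domain QCSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2024, Zhuk showed that the Quantified Constraint Satisfaction Problem (QCSP) of a finite structure is in $\PiTwo$ or $\PSPACE$-complete, and proposed six further dichotomies that would complete the classification.
We show that there is no such classification unless $\PO=\NP$.
If $\PO\neq\NP$, then there are $\coNP$-intermediate finite-domain QCSPs, their degrees contain a dense chain, and neither the tractable nor the intractable templates are recursively enumerable.
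This holds already for templates with constants and for the quantifier prefix $\forall\exists$.
We also prove one of the six dichotomies and show that each of the other five is equivalent to a collapse of the Polynomial Hierarchy.
Our main tool lets a Turing machine control how many universal variables an instance of a given size can use.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

The \emph{Constraint Satisfaction Problem} of a relational structure $\struct{B}$, written $\CSP(\struct{B})$, asks whether a given existentially quantified conjunction of atomic formulas is true in the \emph{template} $\struct{B}$.
For finite templates, this problem is in $\PO$ or $\NP$-complete by the theorem of Bulatov~\cite{bulatov} and Zhuk~\cite{zhukCSP}, and a decidable condition on polymorphisms tells the two cases apart.
The class $\NP$ as a whole behaves differently: by Ladner's theorem~\cite{ladner}, it contains a dense family of intermediate problems unless $\PO=\NP$.
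For every extension of the finite-domain framework, one would like to know which of these two pictures applies.

One extension admits infinite $\omega$-categorical templates.
Bodirsky and Grohe~\cite{bodirskygrohe} found $\coNP$-intermediate problems among their CSPs, assuming $\PO\neq\NP$, and there is no dichotomy even for stable $\omega$-categorical templates~\cite{stable}.
Guzm\'an-Pro and Rydval~\cite{source} showed that every level of the Polynomial Hierarchy has a complete $\omega$-categorical CSP.
Their proof passes through a second extension, the \emph{Quantified} CSP (QCSP), which keeps the template finite and admits universal quantifiers in the input.
They ask whether every finite-domain QCSP, with or without a bound on alternation, is polynomial-time equivalent to an $\omega$-categorical CSP, and they point to the unusual complexity classes that such an equivalence would carry over.
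Behind these questions lies an older one, which goes back to Schaefer~\cite{schaefer} and is the subject of this article: \emph{which complexities do finite-domain QCSPs have?}

For a long time, the only known answers were $\PO$, $\NP$-complete, and $\PSPACE$-complete~\cite{games}.
A conjecture of Chen~\cite{chen} predicted that nothing else occurs for templates with constants.
Zhuk and Martin~\cite{monsters} refuted it with QCSPs complete for $\coNP$, $\DP$, and $\ThTwo$, and they classified the three-element templates with constants.
Zhuk~\cite{zhukQCSP} then added a $\PiTwo$-complete example and proved that there is a gap above it.

\begin{theorem}[Theorem~4 in~\cite{zhukQCSP}]\label{thm:gap}
For every finite structure $\struct{B}$, the problem $\QCSP(\struct{B})$ is in $\PiTwo$ or $\PSPACE$-complete.
\end{theorem}

Zhuk suggested that these seven classes may be the only ones.
He asked~\cite[Question~5]{zhukQCSP} whether every finite-domain QCSP is
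\begin{enumerate}[label=(D\arabic*)]
\item $\PiTwo$-hard or in $\ThTwo$;
\item $\ThTwo$-hard or in $\DP$;
\item $\DP$-hard or in $\NP\cup\coNP$;
\item $\NP$-hard or in $\coNP$;
\item $\coNP$-hard or in $\NP$;
\item in $\PO$, or $\NP$-hard, or $\coNP$-hard.
\end{enumerate}
Intermediate problems are known in the neighbouring setting of circuits over finite algebras.
The examples of Idziak, Kawa{\l}ek, and Krzaczkowski~\cite{ikk} rest on the Exponential Time Hypothesis and on a conjectured lower bound for modular circuits.
We obtain intermediate QCSPs from $\PO\neq\NP$ alone, and we determine the status of all six statements.

\subsection{Contribution}

We write $\leq$ for polynomial-time many-one reducibility, $<$ for its strict part, and $\AEQ(\struct{A})$ for the restriction of $\QCSP(\struct{A})$ to the quantifier prefix $\forall\exists$.
The further restriction to at most $|A|$ universal variables is the \emph{base problem} $\Base(\struct{A})$.
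It is equivalent to a finite-domain CSP (Lemma~\ref{lem:base}).

Our technical contribution is a construction that we call the \emph{QCSP brake}.
It takes a Turing machine whose states are coloured green and red, and which runs forever on the empty input.
The machine is \emph{eventually green} if it visits only green states from some time on, and \emph{eventually red} is defined likewise.

\begin{theorem}\label{thm:brake}
Given a finite structure $\struct{A}$ and a machine $M$, one can compute a finite structure $\struct{A}_M$, which has constants if $\struct{A}$ does, such that:
\begin{enumerate}
\item\label{it:always} $\QCSP(\struct{A}_M)\leq\AEQ(\struct{A})$;
\item\label{it:green} if $M$ is eventually green, then $\AEQ(\struct{A})\leq\AEQ(\struct{A}_M)$;
\item\label{it:red} if $M$ is eventually red, then $\QCSP(\struct{A}_M)\leq\Base(\struct{A})$.
\end{enumerate}
\end{theorem}

The starting point is a discovery of Zhuk and Martin~\cite{monsters}: a QCSP can be tractable because the relations needed for hardness have only exponentially long definitions.
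We put this length under the control of $M$.
An instance over $\struct{A}_M$ can use $r$ universal variables together only if it contains a derivation, in a fixed calculus, over the set of these variables (Section~\ref{sect:compilation}).
The shortest derivations have polynomial length if $M$ is eventually green and exponential length if $M$ is eventually red (Section~\ref{sect:brake}).

Machines have been encoded in the generation of subalgebras before, notably by McKenzie~\cite{mckenzie} and Kozik~\cite{kozik}.
The difficulty here is that a true instance stays true when universal variables are identified.
A template therefore cannot demand that the variables naming the cells of a computation are distinct.
We design rules under which \emph{every} derivation over a large set has a branch where a long computation is represented faithfully, while the branches can be organised so that there are only polynomially many of them.

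The first consequence is that the complexity of a QCSP cannot be read off its template.

\begin{theorem}\label{thm:undecidable}
Given a Turing machine $T$, one can compute finite structures $\struct{B}$ and $\struct{B}'$ with constants such that:
\begin{itemize}
\item if $T$ halts, then $\QCSP(\struct{B})$ is in $\PO$ and $\QCSP(\struct{B}')$ is $\coNP$-complete;
\item otherwise, $\QCSP(\struct{B})$ is $\coNP$-complete and $\QCSP(\struct{B}')$ is in $\PO$.
\end{itemize}
Hence, if $\PO\neq\NP$, neither the set of finite structures with a QCSP in $\PO$ nor its complement is recursively enumerable.
\end{theorem}

In particular, unless $\PO=\NP$, no effective list of finite polymorphism conditions covers exactly the tractable templates, and no effective list of finite gadgets covers exactly the others.
The second consequence is a version of Ladner's density theorem.

\begin{theorem}\label{thm:density}
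Let $\struct{A}_0$ and $\struct{A}_1$ be finite structures with $\AEQ(\struct{A}_0)<\AEQ(\struct{A}_1)$, and suppose that both or neither of these problems are $\NP$-hard.
Then there is a finite structure $\struct{B}$, which has constants if $\struct{A}_0$ and $\struct{A}_1$ do, such that
\[
\AEQ(\struct{A}_0)<\AEQ(\struct{B})\leq\QCSP(\struct{B})<\AEQ(\struct{A}_1).
\]
\end{theorem}

The boundary of $\NP$-hardness, which Theorem~\ref{thm:density} leaves out, is where one of Zhuk's dichotomies does hold.

\begin{theorem}\label{thm:six}
Statement \textup{(D4)} is true. Moreover:
\begin{itemize}
\item \textup{(D1)} holds if and only if $\ThTwo=\PiTwo$;
\item \textup{(D2)} holds if and only if $\DP=\PiTwo$;
\item each of \textup{(D3)} and \textup{(D5)} holds if and only if $\NP=\coNP$;
\item \textup{(D6)} holds if and only if $\PO=\NP$.
\end{itemize}
The same equivalences hold for templates with constants.
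\end{theorem}

The last item comes from our main theorem.

\begin{theorem}\label{thm:main}
Suppose that $\PO\neq\NP$.
Then there is a finite structure $\struct{B}$ with constants such that $\QCSP(\struct{B})$ is in $\coNP$ but is not in $\PO$, not $\NP$-hard, and not $\coNP$-hard.
The same is true of its restriction to any quantifier prefix containing $\forall\exists$.
The degrees of such QCSPs contain a chain of order type $(\mathbb{Q};<)$.
\end{theorem}

\section{Preliminaries}\label{sect:prelims}

We write $[n]$ for $\{1,\dots,n\}$.
Hardness and completeness refer to $\leq$.
For decision problems $L$ and $L'$, we write $L\wedge L'$ for the problem $\{(u,v)\mid u\in L,\ v\in L'\}$.
The classes $\DP$ and $\ThTwo$ are closed under $\leq$, have complete problems, and satisfy $\NP\cup\coNP\subseteq\DP\subseteq\ThTwo\subseteq\PiTwo$.

\subsection{Structures}
From now on, all structures have a finite non-empty domain and a finite relational signature.
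The domain of $\struct{A}$ is $A$.
A structure \emph{has constants} if every singleton $\{a\}$ is one of its unary relations.
The structure $\struct{B}_0\otimes\struct{B}_1$ has domain $B_0\times B_1$, and its signature is the disjoint union of the two signatures.
A relation of $\struct{B}_i$ constrains the $i$th coordinates and leaves the other coordinates free.
If both factors have constants, we add the constants of the product; each is a conjunction of two existing relations.

\subsection{Logic}
A \emph{sentence} is a prenex first-order sentence whose quantifier-free part is a conjunction of relational atoms, equalities, and $\bot$.
It is evaluated by the usual game between an \emph{existential player} (EP) and a \emph{universal player} (UP).
Over a structure with at least two elements, equalities can be eliminated as follows.
Group the variables into the classes generated by the equality atoms.
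If some class contains a universal variable that is not its outermost member, the sentence is false.
Otherwise, replace every variable by the outermost member of its class.

A sentence holds in $\struct{B}_0\otimes\struct{B}_1$ if and only if, for $i=0,1$, it holds in $\struct{B}_i$ after the relational atoms of the other signature are deleted.
Indeed, the EP can run two strategies in parallel, and can project a strategy by fixing the other coordinate of the moves of the UP.
For factors with at least two elements, this gives
\begin{equation}\label{eq:product}
\begin{aligned}
\AEQ(\struct{B}_i)&\leq\AEQ(\struct{B}_0\otimes\struct{B}_1),\\
\QCSP(\struct{B}_0\otimes\struct{B}_1)&\leq\QCSP(\struct{B}_0)\wedge\QCSP(\struct{B}_1).
\end{aligned}
\end{equation}

\subsection{Quantified constraint satisfaction problems}
The problem $\QCSP(\struct{A})$ asks whether a given sentence holds in $\struct{A}$.
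A list of $\forall\exists$-sentences can be merged into one by sharing the universal variables and keeping the existential variables apart.
Thus a list of instances of $\AEQ(\struct{A})$, or of $\Base(\struct{A})$, amounts to a single instance.

\begin{lemma}\label{lem:base}
$\Base(\struct{A})$ is in $\PO$ or $\NP$-complete.
\end{lemma}
\begin{proof}
Name the universal variables $z_a$ for $a\in A$.
A family of Skolem functions is the same as a solution in the direct power of $\struct{A}$ with index set $A^A$, where $z_a$ is interpreted as the $a$th projection.
So $\Base(\struct{A})$ is equivalent to the CSP of this power expanded by singleton relations for the projections.
Apply the dichotomy theorem~\cite{bulatov,zhukCSP}.
\end{proof}

Let $\Phi$ be a sentence with universal variables $x_1,\dots,x_n$, in this order, and with quantifier-free part $\phi$.
The UP \emph{wins on} $P\subseteq A^n$ if replacing $\phi$ by $((x_1,\dots,x_n)\in P\rightarrow\phi)$ yields a false statement.
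The next lemma uses $|A|$ universal variables in place of constants, a device that also appears in~\cite{zhukQCSP}.

\begin{lemma}\label{lem:unfold}
From $\Phi$ and $P$, one can compute in polynomial time an instance $\Phi_P$ of $\Base(\struct{A})$ that is true if $\Phi$ is true, and false if the UP wins on $P$.
\end{lemma}
\begin{proof}
The universal variables of $\Phi_P$ are the $z_a$.
For each $p\in P$, take a copy of $\phi$ in which $x_i$ is replaced by $z_{p_i}$, and each existential variable $y$ preceded by exactly $i$ universal variables is replaced by an existential variable $y^{p_1\cdots p_i}$.
Skolem functions for $\Phi$ satisfy all copies, whatever the values of the $z_a$.
Conversely, a solution for $z_a=a$ is a strategy for the EP that succeeds against all plays in $P$.
\end{proof}

\subsection{Machines and tilings}
A \emph{machine} $M$ is a deterministic Turing machine with a total transition function and with each state coloured green or red.
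It has one initially blank tape with cells $1,2,\dots$, and a move to the left from cell $1$ leaves the head in place.
The initial configuration occurs at time $1$, with the head on cell $1$.
Let $J(M)$ be the set of times at which $M$ is in a red state.

A \emph{tiling system} consists of a finite set $\Gamma$ of tiles, horizontal and vertical compatibility relations, and sets of left, right, bottom, and top tiles.
A \emph{$j$-tiling} is a map $\tau\colon[j]^2\to\Gamma$ in which adjacent tiles are compatible and each side of the square carries only tiles of the corresponding set.
The first coordinate is the horizontal one.
The following is standard.

\begin{lemma}\label{lem:tiling}
From $M$ one can compute a tiling system that has a $j$-tiling if and only if $j\notin J(M)$.
If it exists, the $j$-tiling is computable in time polynomial in $j$.
\end{lemma}
\begin{proof}
The content of a cell is its symbol, together with the state if the head is there.
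An extra cell $0$ has content $\#$.
Tiles are triples of contents.
Horizontal neighbours must overlap in two entries.
The middle entry of a tile must be the content that the transition function computes from the tile below.
Left tiles begin with $\#$, right tiles end with a blank without the head, bottom tiles occur in the initial configuration, and top tiles have no red state in the middle.
The head does not reach cell $j+1$ by time $j$.
Hence the only map satisfying all conditions except possibly the one on the top side sends $(a,b)$ to the contents of cells $a-1,a,a+1$ at time $b$.
It satisfies the top condition exactly if $j\notin J(M)$.
\end{proof}

\section{Compilation lemma}\label{sect:compilation}

In this section we define calculi whose statements speak about relations on a finite set.
We then compile any such calculus into a finite template (Lemma~\ref{lem:compilation}).
The calculus behind the QCSP brake is given in Section~\ref{sect:brake}.

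\subsection{Calculi}
Let $S$ be a finite non-empty set.
An \emph{entry} is a pair $(x,D)$ with $x\in D\subseteq S$.
It is \emph{below} the entry $(x',D')$ if $x=x'$ and $D\subseteq D'$.
A \emph{table} is a set of pairwise incomparable entries.
For a set $\mathcal{E}$ of entries, $\min\mathcal{E}$ is the table of its minimal members.
An \emph{object over $S$} has one of six \emph{types}: it is an element of $S$, a relation on $S$ of arity $1$, $2$, $3$, or $4$, or a table.
The \emph{basic operations} are:
\begin{itemize}
\item the unary relation $S$, the empty relations, the empty table, and the \emph{discrete} table $\Delta=\{(x,\{x\})\mid x\in S\}$, all as nullary operations;
\item the singleton $\{x\}$ of an element;
\item unions, Cartesian products, projections, and coordinate permutations of relations, within arities $1$ to $4$;
\item $\langle x,D\rangle=\{(x,D\cup\{x\})\}$, \ $\cT\sqcup\cU=\min(\cT\cup\cU)$, and $\dom\cT=\{x\mid (x,D)\in\cT\}$.
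\end{itemize}
A map $\alpha$ defined on $S$ acts on elements and relations by taking images, and on tables by $\alpha(\cT)=\min\{(\alpha(x),\alpha(D))\mid(x,D)\in\cT\}$.
Since taking images preserves the order on entries, we have the following.

\begin{observation}\label{obs:commute}
The map $\alpha$ carries each basic operation over $S$ to the same operation over $\alpha(S)$. \hfill\qedsymbol
\end{observation}

\begin{definition}
\emph{Terms} are built from typed variables by basic operations.
A \emph{calculus} has finitely many \emph{predicates} with typed arguments, among them a nullary predicate $\Goal$, and finitely many \emph{rules}.
A rule has a conclusion and finitely many premises, all of which are predicates applied to terms, and finitely many side conditions, which are equations between terms.

A \emph{fact over $S$} is a predicate applied to objects over $S$.
A \emph{derivation over $S$} is a finite sequence of facts, each annotated with a rule and a valuation of its variables.
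The valuation must satisfy the side conditions, turn the conclusion into the given fact, and turn the premises into earlier facts.
We write $\ell(r)$ for the least length of a derivation of $\Goal$ over a set of size $r$, with $\ell(r)=\infty$ if there is none.
\end{definition}

An inclusion $R\subseteq R'$ is an admissible side condition, as it says $R\cup R'=R'$.
Disequalities, intersections, and complements are not available.

\begin{lemma}\label{lem:compilation}
Given a structure $\struct{A}$ and a calculus, one can compute a structure $\struct{B}$, which has constants if $\struct{A}$ does, for which the following tasks are solvable in polynomial time.
\begin{enumerate}
\item\label{it:decode} Given a sentence $\Phi$ over $\struct{B}$ with $n$ variables, compute a list of $\forall\exists$-sentences over $\struct{A}$ that are all true if and only if $\Phi$ is true.
Each of them has no universal variables, or has at most $r$ universal variables for some $r$ with $\ell(r)\leq n$.
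\item\label{it:encode} Given a $\forall\exists$-sentence $\Psi$ over $\struct{A}$ and a derivation of $\Goal$ over the set of its universal variables, compute a $\forall\exists$-sentence over $\struct{B}$ that is true if and only if $\Psi$ is true.
\end{enumerate}
\end{lemma}

\subsection{Colourings}
Let $C$ be the disjoint union of $A$ and five \emph{markers} $\mathbf{1},\dots,\mathbf{5}$.
Let $X$ be a finite set of variables, disjoint from $C$.
A \emph{colouring} is a map $\alpha\colon X\cup C\to C$ that is the identity on $C$.
Two objects over $X\cup C$ are \emph{equivalent} if they have the same image under every colouring.
An object is \emph{plain} if no marker occurs in it.

\begin{lemma}\label{lem:equivalence}
\begin{enumerate}
\item\label{it:plain} Equivalent plain objects are equal. A unary relation equivalent to a plain one is plain.
\item\label{it:test} For fixed $C$, equivalence is decidable in polynomial time.
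\end{enumerate}
\end{lemma}
\begin{proof}
Elements can be treated as singleton relations.
Note also that two tables differ if and only if one of them has an entry with no entry of the other below it.

For~\eqref{it:plain}, let $R,R'$ be plain relations and $t\in R\setminus R'$.
Colour the variables of $t$ injectively with markers from $\mathbf{1},\dots,\mathbf{4}$, and all other variables with $\mathbf{5}$.
Then $t$ is the only plain tuple with image $\alpha(t)$, so $\alpha(R)\neq\alpha(R')$.
Now let $\cT,\cT'$ be plain tables, and let $(x,D)\in\cT$ have no entry of $\cT'$ below it.
Colour $x$ with $\mathbf{1}$ if it is a variable, the other variables of $D$ with $\mathbf{2}$, and the remaining variables with $\mathbf{3}$.
Within $X\cup A$, the preimages of $\alpha(x)$ and $\alpha(D)$ are $\{x\}$ and $D$.
So $\alpha(\cT)$ has an entry below $(\alpha(x),\alpha(D))$ and $\alpha(\cT')$ does not.
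The second assertion follows by taking a colouring with $\alpha(X)\subseteq A$.

For~\eqref{it:test}, we show that polynomially many colourings suffice.
Suppose that $t\in R$ and $\alpha(t)\notin\alpha(R')$.
Recolour all variables outside $t$ with one colour that does not occur in $\alpha(t)$.
A tuple whose new image is $\alpha(t)$ contains no recoloured variable, so it is not in $R'$.
Thus at most $|C|^5$ colourings need to be tried for each $t$.

Suppose next that $(x,D)\in\cT$ and that no entry of $\alpha(\cT')$ is below $(\alpha(x),\alpha(D))$.
Define $\beta$ as follows.
Put $\beta(x)=\alpha(x)$.
Give all other variables in $D$ one colour from $\alpha(D)$, different from $\alpha(x)$ if possible.
Give all variables outside $D$ one colour different from $\alpha(x)$, outside $\alpha(D)$ if possible.
Then $\beta(D)\subseteq\alpha(D)$.
Moreover, $\beta(y)=\alpha(x)$ implies $\alpha(y)=\alpha(x)$, and $\beta(y)\in\alpha(D)$ implies $\alpha(y)\in\alpha(D)$.
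Hence no entry of $\beta(\cT')$ is below $(\beta(x),\beta(D))$.
Thus at most $|C|^3$ colourings need to be tried for each entry.
\end{proof}

\subsection{The template}
The domain of $\struct{B}$ is the disjoint union of the following \emph{sorts}:
\begin{itemize}
\item the \emph{raw} sort, a copy of $C$;
\item the \emph{ground} sort, consisting of the non-empty sets $W\subseteq C$;
\item for each type, the pairs $(W,o)$, where $o$ is an object of this type over a ground $W$;
\item for each predicate, the pairs $(W,F)$, where $F$ is a fact with this predicate over a ground $W$;
\item the \emph{payload} sort, consisting of the pairs $(W,a)$ for grounds $W\subseteq A$ and $a\in A$, and the pairs $(W,\ast)$ for grounds $W\not\subseteq A$;
\item the sort $\{\idle\}$.
\end{itemize}
We call $W$ the ground of a pair $(W,\cdot)$.
The \emph{gates} are the following partial functions between sorts.
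Those in (G3)--(G5) are undefined unless all inputs have the same ground $W$.
\begin{enumerate}[label=(G\arabic*)]
\item One gate maps a raw $c$ to the ground $\{c\}$. Another maps two grounds to their union.
\item One gate maps a ground $W$ and a raw $c$ to the element $(W,c)$, provided that $c\in W$.
\item For each basic operation, a gate takes a ground $W$ and the arguments, and returns the value of the operation over $W$.
\item For each rule, a gate takes a ground $W$, an object for each variable, and a fact for each premise.
It is defined if the objects satisfy the side conditions and turn the premises into the given facts.
It returns the conclusion.
\item The \emph{link} gate takes $(W,\Goal)$ and an element $(W,c)$.
It returns the payload $(W,c)$ if $W\subseteq A$, and $(W,\ast)$ otherwise.
\end{enumerate}

The structure $\struct{B}$ has the following relations.
For each gate $g$ with $k$ inputs, the \emph{gate relation} consists of all $(b_1,\dots,b_k,b)\in B^{k+1}$ such that:
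\begin{itemize}
\item raw values occur only in input positions where $g$ expects the raw sort;
\item if every $b_i$ has the expected sort, then $g(b_1,\dots,b_k)$ is defined and equals $b$.
\end{itemize}
Relations of this kind, which impose no computation on ill-sorted inputs, were used for Boolean gates in~\cite{monsters}.
Next, let $R$ be a relation of $\struct{A}$, the equality on $A$, or $A^2$.
The \emph{payload relation} $\hat R$ consists of the tuples
\begin{itemize}
\item $((W,a_1),\dots,(W,a_k))$ with $W\subseteq A$ and $(a_1,\dots,a_k)\in R$;
\item $((W,\ast),\dots,(W,\ast))$ with $W\not\subseteq A$;
\item $(\idle,\dots,\idle)$.
\end{itemize}
Finally, if $\struct{A}$ has constants, we add all constants to $\struct{B}$.

\begin{proof}[Proof of Lemma~\ref{lem:compilation}]
For~\eqref{it:decode}, let $X$ be the set of universal variables of $\Phi$.
To \emph{reject} means to output the sentence $\bot$.
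We eliminate equalities, and we reject if $\Phi$ contains $\bot$.
We also reject if a universal variable occurs in an atom anywhere except in a raw input position of a gate relation, since the UP can violate such an atom.

\emph{Expressions.}
An \emph{expression} of a given sort is defined like a member of that sort, with $X\cup C$ in place of $C$.
The exception is that a payload expression consists of a ground only.
A colouring $\alpha$ turns an expression $e$ into a member $\alpha(e)$ of its sort, or into a ground in the payload case.
Equivalence of expressions is defined componentwise.

We apply a gate to expressions as follows.
Let $S$ be the union of the input grounds, together with the raw input if there is one.
The domain of the gate is described by equations between grounds and between values of terms.
We evaluate the terms over $S$ and test these equations up to equivalence.
If all tests succeed, we compute the output over $S$.
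By Observation~\ref{obs:commute}, the tests succeed if and only if the gate is defined on the images of the inputs under every colouring $\alpha$.
In that case, the output $e$ is such that $\alpha(e)$ is the value of the gate on these images, or the ground of that value for the link gate.

\emph{The algorithm.}
Label each $x\in X$ with the raw expression $x$.
Then process each atom once, as soon as one of the following steps applies to it.
\begin{itemize}
\item An atom stating that $y$ is the constant $b$ proposes the label $b$ for $y$. If $b$ is a payload, the label is the payload expression given by its ground.
\item If all inputs of a gate atom have labels of the expected sorts, apply the gate. Reject if a test fails, and otherwise propose the result for the output variable.
\item If a variable of a payload atom has a payload label, propose this label for all variables of the atom.
\end{itemize}
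A variable keeps the first label proposed for it.
We reject if a later proposal has a different sort or is not equivalent.
When no step applies any more, we reject in each of the following cases:
\begin{itemize}
\item a variable with a raw label occurs in a gate atom outside the raw input positions;
\item a variable in a payload atom has a label that is neither a payload nor $\idle$;
\item for the label $e$ of an existential variable $y$, the value $\alpha(e)$ depends on the colours of universal variables quantified after $y$.
\end{itemize}
The last condition is tested by replacing these later variables by one fixed element of $A$ and checking that the result is equivalent to $e$.
All labels have polynomial size: relations have bounded arity, and each atom creates only boundedly many new entries apart from those of the form $(x,\{x\})$.
By Lemma~\ref{lem:equivalence}\eqref{it:test}, the procedure takes polynomial time.

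Suppose that we have not rejected.
The payload atoms divide the variables with payload labels into connected \emph{components}.
The grounds within a component are equivalent.
We call a component \emph{plain} if they are plain.
By Lemma~\ref{lem:equivalence}\eqref{it:plain}, they are then all equal to a single set $S\subseteq X\cup A$.
For each plain component we output a sentence over $\struct{A}$.
It quantifies universally over $S\cap X$ and then existentially over the component, and it has the following atoms:
\begin{itemize}
\item $R(\bar y)$ for each payload atom $\hat R(\bar y)$ in the component;
\item $y=c$ for each processed link atom with output $y$ in the component and with element input labelled $(S,c)$;
\item $y=a$ for each atom stating that a variable $y$ of the component is a constant $(W,a)$.
\end{itemize}
Elements of $A$ occur in these atoms only if $\Phi$ uses constants, and then $\struct{A}$ has constants too.

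\emph{Correctness.}
Suppose that $\Phi$ is true, and fix a winning strategy for the EP.
Given a colouring $\alpha$, let the UP play the raw value $\alpha(x)$ for each $x\in X$.
By induction along the algorithm, whenever $e$ is proposed for $y$, the variable $y$ receives the value $\alpha(e)$, or a payload with ground $\alpha(e)$.
This holds for all $\alpha$, and the move for $y$ depends only on earlier moves.
Therefore the algorithm does not reject.
If $\alpha(X)\subseteq A$, the second coordinates of the values on a plain component satisfy the atoms of its sentence.
So all output sentences are true.

Conversely, suppose that the algorithm does not reject and that all output sentences are true.
Fix Skolem functions for them.
The EP reads a colouring $\alpha$ from the moves of the UP, treating any move that is not raw as $\mathbf{1}$.
Unlabelled variables get the value $\idle$.
An existential variable with a label $e$ that is not a payload gets $\alpha(e)$, which is determined by the earlier moves.
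Now consider a variable with a payload label $S$.
If $\alpha(S)\not\subseteq A$, it gets $(\alpha(S),\ast)$.
Otherwise its component is plain, and it gets $(\alpha(S),a)$, where $a$ is given by its Skolem function applied to $\alpha|_{S\cap X}$.
This is a legal move, because a plain ground depends on each of its variables, so all of $S\cap X$ has been played.
All processed atoms are satisfied.
An unprocessed gate atom has an input of the wrong sort and no misplaced raw value, and an unprocessed payload atom receives $(\idle,\dots,\idle)$.
So the EP wins.

\emph{The size bound.}
Consider a plain component whose ground $S$ contains a variable.
By Lemma~\ref{lem:equivalence}\eqref{it:plain}, every ground equivalent to $S$ equals $S$.
In particular, no label with such a ground comes from a constant.
The labels of the component therefore originate from a link atom, and so some variable has the label $(S,\Goal)$.
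Likewise, each label $(S,F)$ with a fact $F$ was produced by a gate of kind (G4) from earlier labels with ground $S$.
Objects over $S$ are plain, so the equations tested at that gate hold exactly.
These facts, in the order in which they were assigned, form a derivation of $\Goal$ over $S$ of length at most $n$.
Hence $\ell(|S|)\leq n$.

For~\eqref{it:encode}, let $S$ be the set of universal variables of $\Psi$.
We quantify universally over $S$ and existentially over all further variables.
Using (G1) and (G2), we produce variables with labels $S$ and $(S,x)$ for $x\in S$.
Every object over $S$ is obtained from elements by a number of basic operations that is polynomial in its size.
So (G3) produces all objects in the valuations of the derivation, and (G4) then produces its facts.
For each $x\in S$, a link atom produces a variable $\hat x$ from $(S,\Goal)$ and $(S,x)$.
For each existential variable $y$ of $\Psi$, we take a new variable $\hat y$.
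We translate the atoms of $\Psi$ into payload atoms on these variables, keeping $\bot$ as it is.
Finally, we join all hatted variables by the payload relation of $A^2$.
If $\Psi$ contains $\bot$, both sentences are false.
Otherwise the algorithm above does not reject, finds a single component, and outputs a sentence equivalent to $\Psi$.
\end{proof}

\section{The QCSP brake}\label{sect:brake}

Fix a machine $M$, the set $J=J(M)$, and the tiling system from Lemma~\ref{lem:tiling}.
We construct a calculus for which $\ell$ is polynomial if $J$ is finite and exponential if $J$ is cofinite.

\subsection{Records}
The \emph{record} of a sequence $D_1,\dots,D_j$ of non-empty subsets of $S$ is the triple $\sigma=(U,O,N)$ with
\[
U=\bigcup_{a}D_a,\qquad O=\bigcup_{a<b}D_a\times D_b,\qquad N=\bigcup_{b\neq a+1}D_a\times D_b,
\]
where $a,b$ range over $[j]$.
The empty sequence has the record $\sigma_0=(\emptyset,\emptyset,\emptyset)$.
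Write $\pi_1,\pi_2$ for the two projections of a binary relation.
Appending a set $D$ changes the record to the following triple of terms:
\[
\sigma+D=\big(U\cup D,\ \ O\cup(U\times D),\ \ N\cup(\pi_1(O)\times D)\cup(D\times(U\cup D))\big).
\]
For binary relations $\bar T=(T_\gamma)_{\gamma\in\Gamma}$, let $\Tiled(\sigma,\bar T)$ be the following list of conditions.
\begin{enumerate}[label=(T\arabic*)]
\item $U\times U\subseteq\bigcup_\gamma T_\gamma$.
\item $\pi_1(T_\gamma)\subseteq\pi_2(O)$ unless $\gamma$ is a left tile, and $\pi_1(T_\gamma)\subseteq\pi_1(O)$ unless $\gamma$ is a right tile.
\item $\pi_2(T_\gamma)\subseteq\pi_2(O)$ unless $\gamma$ is a bottom tile, and $\pi_2(T_\gamma)\subseteq\pi_1(O)$ unless $\gamma$ is a top tile.
\item If $\delta$ may not stand to the right of $\gamma$, then all $(x,y,x',y')\in T_\gamma\times T_\delta$ satisfy $N(x,x')\vee O(y,y')\vee O(y',y)$.
\item If $\delta$ may not stand above $\gamma$, then all $(x,y,x',y')\in T_\gamma\times T_\delta$ satisfy $N(y,y')\vee O(x,x')\vee O(x',x)$.
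\end{enumerate}
All of these are inclusions between terms.
In (T4) and (T5), the right-hand side is a union of coordinate permutations of $N\times S\times S$ and $O\times S\times S$.

We say that $D_1,\dots,D_j$ \emph{have private elements} if there are $x_1,\dots,x_j$ such that $x_a\in D_b$ if and only if $a=b$.

\begin{lemma}\label{lem:record}
Let $\sigma$ be the record of $D_1,\dots,D_j$, where $j\geq1$.
\begin{enumerate}
\item\label{it:complete} If $j\notin J$, then relations $\bar T$ with $\Tiled(\sigma,\bar T)$ exist and can be computed from the sequence in polynomial time.
\item\label{it:sound} If $j\in J$ and the sets have private elements, then no such relations exist.
\end{enumerate}
\end{lemma}
\begin{proof}
For~\eqref{it:complete}, take a $j$-tiling $\tau$, and let $T_\gamma$ be the union of the sets $D_a\times D_b$ with $\tau(a,b)=\gamma$.
Conditions (T1)--(T3) hold because $\pi_1(O)=\bigcup_{a<j}D_a$ and $\pi_2(O)=\bigcup_{a>1}D_a$.
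If $\tau(a',b')$ may not stand to the right of $\tau(a,b)$, then $a'\neq a+1$ or $b\neq b'$.
This gives (T4), and (T5) is symmetric.

For~\eqref{it:sound}, let $x_1,\dots,x_j$ be private elements.
Then $O(x_a,x_b)$ holds exactly for $a<b$, and $N(x_a,x_b)$ holds exactly for $b\neq a+1$.
Also $x_1\notin\pi_2(O)$ and $x_j\notin\pi_1(O)$.
Suppose that $\Tiled(\sigma,\bar T)$ holds.
By (T1), we can choose $\tau(a,b)$ with $(x_a,x_b)\in T_{\tau(a,b)}$.
By (T2)--(T5), $\tau$ is a $j$-tiling, contrary to $j\in J$.
\end{proof}

\subsection{The rules}
We allow premises of the form $\bigwedge_{(x,D)\in\cU}F(\bar v,D)$, where $F(\bar v,D)$ is a predicate applied to terms in the variables $\bar v$ and $D$.
Such a premise abbreviates $F'(\bar v,\cU)$ for a new predicate $F'$ with the two rules
\[
F'(\bar v,\emptyset)\leftarrow{},\qquad\qquad
F'(\bar v,\cV\sqcup\langle x,D\rangle)\leftarrow F'(\bar v,\cV),\ F(\bar v,D\cup\{x\}).
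\]
By induction, $F'(\bar v,\cU)$ can occur in a derivation only after $F(\bar v,D)$ has occurred for every $(x,D)\in\cU$.
Conversely, it follows from these facts in $|\cU|+1$ steps.
Taking $\cU=\Delta$ gives conjunctions over all $z\in S$.

In the rules below, $\cT,\cU$ are tables, $K,L,L_0,L_1,Z,D$ are unary relations, $E$ and the $T_\gamma$ are binary relations, $x,y,z$ are elements, and $\sigma$ stands for three variables $(U,O,N)$.
\begin{align*}
\Goal&\leftarrow\Start(\Delta)\tag{R1}\\
\Start(\cT)&\leftarrow\Walk(\cT,\sigma_0,\{z\},S,S)\tag{R2}\\
\Walk(\cT,\sigma,Z,K,\{x\})&\leftarrow\tag{R3}\\
\Walk(\cT,\sigma,Z,K,L_0\cup L_1)&\leftarrow\dom\cU=K,\ \textstyle\bigwedge_{(x,D)\in\cU}\Walk(\cT,\sigma,Z,K,D),\tag{R4}\\
&\phantom{{}\leftarrow{}}\Offer(\cT,\sigma,Z,\cU,L_0),\ \Offer(\cT,\sigma,Z,\cU,L_1)\\
\Offer(\cT,\sigma,Z,\cU,L)&\leftarrow\Start(\cU)\tag{R5}\\
\Offer(\cT,\sigma,Z,\cU,L)&\leftarrow\textstyle\bigwedge_{(x,D)\in\cT}\Test(\cT,\sigma+D,Z,L)\tag{R6}\\
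\Test(\cT,\sigma,Z,L)&\leftarrow\Tiled(\sigma,\bar T),\ \Walk(\cT,\sigma,Z,L,L)\tag{R7}\\
\Test(\cT,\sigma,Z,L)&\leftarrow\Pay(\cT,\sigma,Z,L,Z\times Z)\tag{R8}\\
\Pay(\cT,\sigma,Z,L,E\cup\{(x,y)\})&\leftarrow\textstyle\bigwedge_{z\in S}\Pay(\cT,\sigma,Z\cup\{z\},L,E)\tag{R9}\\
\Pay(\cT,\sigma,Z,L,\emptyset)&\leftarrow\Walk(\cT,\sigma,Z,L,L)\tag{R10}
\end{align*}

As is customary in proof complexity~\cite{pudlak}, it helps to read a derivation backwards as a game.
A prover justifies the current fact, and a sceptic chooses the premise to examine next.
The sceptic draws sets from the table $\cT$ and tries to build a long record with private elements.
Whenever the length of such a record lies in $J$, the prover must use (R8), which lets the sceptic enlarge $Z$ in many ways.
This is what makes derivations long.

Each draw has to be earned by a walk from $K$ down to a set $L$.
The walk also produces a new table $\cU$, and (R5) allows the prover to start afresh with it.
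An efficient prover does so whenever $\cU$ has fewer distinct sets than $\cT$.
The cost of all draws is then covered by a single path in a binary tree.
On the other hand, restarts cannot go on forever, because derivations are finite.
The next two lemmas make this precise.
Put
\[
q(j)=|J\cap[j]|,\qquad t(0)=1,\qquad t(i+1)=t(i)+t(i)^2.
\]

\subsection{Short derivations}

\begin{lemma}\label{lem:short}
If $J$ is finite, then a derivation of $\Goal$ over a set of size $r=2^m$, $m\geq1$, can be computed in time polynomial in $r$.
\end{lemma}
\begin{proof}
Let $S=\{0,1\}^m$.
For a binary word $u$ of length at most $m$, let $S_u$ be the set of its extensions in $S$.
For $h\geq1$ with $|u|+h\leq m$, define the table
\[
\cT_{u,h}=\{(x,S_{uu'})\mid u'\in\{0,1\}^h,\ x\in S_{uu'}\}.
\]
Its \emph{blocks} are the $2^h$ sets $S_{uu'}$.
We have $\dom\cT_{u,h}=S_u$, and $\Delta=\cT_{\varepsilon,m}$ for the empty word $\varepsilon$.

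Let $\cT=\cT_{u,h}$, and let $\sigma$ be the record of a sequence of $j\geq0$ blocks of $\cT$, with repetitions allowed.
We call the following facts \emph{regular}:
\begin{itemize}
\item $\Start(\cT)$;
\item $\Walk(\cT,\sigma,Z,S_v,S_w)$, where $v$ is a prefix of $w$, $jh\leq|v|$, and $|Z|\leq t(q(j))$;
\item $\Offer(\cT,\sigma,Z,\cT_{v,g},S_w)$, where $|w|=|v|+g$, $jh\leq|v|$, and $|Z|\leq t(q(j))$;
\item $\Test(\cT,\sigma,Z,S_w)$, where $j\geq1$, $jh\leq|w|$, and $|Z|\leq t(q(j-1))$;
\item $\Pay(\cT,\sigma,Z,S_w,E)$, where $jh\leq|w|$ and $|Z|+|E|\leq t(q(j))$.
\end{itemize}
We list a fact once for each choice of its parameters.
For a given $\cT$, the number of sequences of blocks with $jh\leq m$ is $\sum_{j\leq m/h}2^{jh}\leq2r$.
The sets $Z$ and $E$ have size at most the constant $t(|J|)$, and each remaining parameter takes at most $2r$ values.
So the list has polynomial length.

Each regular fact follows from regular facts as follows.
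\begin{itemize}
\item For $\Start$, use (R2) with any $z$.
\item For $\Walk$ with $|w|=m$, use (R3). If $|w|<m$, use (R4) with $L_i=S_{wi}$ and $\cU=\cT_{v,|w|+1-|v|}$.
\item For $\Offer$ with $g<h$, use (R5). If $g\geq h$, use (R6). Its premises are regular because $(j+1)h\leq|v|+g=|w|$.
\item For $\Test$ with $j\notin J$, use (R7) and Lemma~\ref{lem:record}\eqref{it:complete}. If $j\in J$, use (R8). Its premise is regular because $|Z|+|Z|^2\leq t(q(j))$.
\item For $\Pay$, use (R10) if $E=\emptyset$. Otherwise use (R9), removing one pair from $E$.
\end{itemize}
Order the list by increasing $h$.
For a fixed $h$, put the facts $\Start$ last, and order the others by decreasing $|w|$.
For fixed $h$ and $|w|$, list first $\Walk$, then $\Pay$ by increasing $|E|$, then $\Test$, and then $\Offer$.
Every premise now precedes its conclusion.
We insert the auxiliary facts for the conjunctions, at most $r+1$ for each, and finish with (R1).
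\end{proof}

\subsection{Long derivations}
A table is \emph{$s$-wide} if it has entries $(x_1,D_1),\dots,(x_s,D_s)$ such that $x_a\in D_b$ if and only if $a=b$.

\begin{lemma}\label{lem:wide}
Let $\cU$ be a table with $\dom\cU=K\neq\emptyset$.
If $|D|<|K|/(2s)$ for all $(x,D)\in\cU$, then $\cU$ is $s$-wide.
\end{lemma}
\begin{proof}
Put $d=|K|/(2s)$, and choose an entry $(x,D_x)$ for each $x\in K$.
Join distinct $x,y\in K$ by an edge if $x\in D_y$ or $y\in D_x$.
Every induced subgraph on $k\geq1$ vertices has fewer than $k(d-1)$ edges, and hence a vertex of degree less than $2d-2$.
Repeatedly select such a vertex and delete it with its neighbours.
This gives an independent set of size at least $|K|/(2d)=s$.
\end{proof}

\begin{lemma}\label{lem:long}
If $s\geq1$ and $(4s)^s\leq r\leq t(q(s))$, then $\ell(r)\geq2^{r-1}$.
In particular, if $J$ is cofinite, then $\ell(r)\geq2^{r-1}$ for all sufficiently large $r$.
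\end{lemma}
\begin{proof}
Fix any derivation of $\Goal$ over a set $S$ of size $r$.
We first note the following.
\begin{itemize}
\item[$(\ast)$] If $\Pay(\cT,\sigma,Z,L,E)$ occurs, $\emptyset\neq Z\subseteq Z'\subseteq S$, and $|Z'\setminus Z|\leq|E|$, then the fact $\Walk(\cT,\sigma,Z',L,L)$ occurs earlier.
\end{itemize}
This follows by induction on the position of the fact.
For (R10) we have $Z'=Z$.
For (R9), pass to the premise for some $z\in Z'\setminus Z$, or for some $z\in Z$ if $Z'=Z$.
The last argument loses at most one pair, so the induction hypothesis applies.

The fact $\Start(\Delta)$ occurs, and $\Delta$ is $s$-wide.
Let $\Start(\cT)$ be the \emph{earliest} fact of this form with an $s$-wide table $\cT$.
Fix entries $(x_1,D_1),\dots,(x_s,D_s)$ witnessing this, and let $\sigma_j$ be the record of $D_1,\dots,D_j$.
Let $z_0$ be the element used in the application of (R2) that yields $\Start(\cT)$.

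\smallskip
\emph{Claim.} Let $0\leq j\leq s$, and let $z_0\in Z\subseteq S$ with $|Z|\leq t(q(j))$.
Then a fact $\Walk(\cT,\sigma_j,Z,K,K)$ with $|K|\geq(4s)^{s-j}$ occurs before $\Start(\cT)$.
\smallskip

For $j=0$, this is the premise of (R2).
Assume the claim for some $j<s$, and let $Z'\ni z_0$ have size at most $t(q(j+1))$.
Choose $Z\subseteq Z'$ of size $\min\{|Z'|,t(q(j))\}$ with $z_0\in Z$.
Then $|Z'\setminus Z|\leq|Z|^2$, and $Z=Z'$ if $j+1\notin J$.
Let $K$ be given by the claim for $j$ and $Z$; note that $|K|\geq4s$.

Consider the earliest fact $\Walk(\cT,\sigma_j,Z,K,L)$ with $|L|\geq|K|/(2s)$.
It exists and precedes $\Start(\cT)$, since $L=K$ qualifies.
As $|L|\geq2$, it is derived by (R4), say with $\cU$, $L_0$, and $L_1$.
For each $(x,D)\in\cU$, the fact $\Walk(\cT,\sigma_j,Z,K,D)$ occurs earlier, so $|D|<|K|/(2s)$.
By Lemma~\ref{lem:wide}, $\cU$ is $s$-wide.

Let $K'$ be the larger of $L_0$ and $L_1$, so that $|K'|\geq|K|/(4s)$.
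The premise $\Offer(\cT,\sigma_j,Z,\cU,K')$ is not derived by (R5), because $\Start(\cU)$ would then precede $\Start(\cT)$.
It is therefore derived by (R6), and $\Test(\cT,\sigma_{j+1},Z,K')$ occurs earlier.
If this fact is derived by (R7), then $j+1\notin J$ by Lemma~\ref{lem:record}\eqref{it:sound}.
So $Z=Z'$, and $\Walk(\cT,\sigma_{j+1},Z',K',K')$ is a premise.
If it is derived by (R8), then the same $\Walk$ fact occurs earlier by $(\ast)$.
This proves the claim.

For $j=s$, the claim applies to all $2^{r-1}$ sets $Z$ containing $z_0$, and different sets give different facts.
This proves the first assertion.

Now let $J$ be cofinite, so that $q(s)\geq s-c$ for a constant $c$.
Given a large $r$, let $s$ be maximal with $(4s)^s\leq r$.
Since $t(i)\geq2^{2^{i-1}}$ for $i\geq1$, we have
\[
r<(4s+4)^{s+1}\leq2^{2^{s-c-1}}\leq t(q(s))
\]
once $s$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brake}]
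The calculus above is computable from $M$.
Let $\struct{A}_M$ be the structure that Lemma~\ref{lem:compilation} associates with it and $\struct{A}$.
Item~\eqref{it:always} follows from Lemma~\ref{lem:compilation}\eqref{it:decode} by merging the list.

For~\eqref{it:green}, the set $J$ is finite.
Given a $\forall\exists$-sentence, add unused universal variables until their number is the next power of two that is at least $2$.
Then apply Lemma~\ref{lem:short} and Lemma~\ref{lem:compilation}\eqref{it:encode}.

For~\eqref{it:red}, the set $J$ is cofinite.
By Lemma~\ref{lem:long}, each sentence $\Psi$ produced by Lemma~\ref{lem:compilation}\eqref{it:decode} has $k\leq\log_2n+O(1)$ universal variables.
So $P=A^k$ has polynomial size.
By Lemma~\ref{lem:unfold}, $\Psi$ is equivalent to the instance $\Psi_P$ of $\Base(\struct{A})$, and we merge these instances.
\end{proof}

\section{From machines to intermediate QCSPs}\label{sect:intermediate}

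We now apply the QCSP brake to a variant of the first $\coNP$-complete template of Zhuk and Martin~\cite{monsters}.

\begin{example}\label{ex:nand}
Let $\struct{N}$ have domain $\{0,1,2\}$, all constants, and the relation
\[
\{(a,b,c)\mid\text{if }a,b\in\{0,1\}\text{, then }c=1-ab\}.
\]
The problem $\CSP(\struct{N})$ is in $\PO$: propagate the Boolean values from the constants, give all remaining variables the value $2$, and check the atoms.
Hence $\Base(\struct{N})$ is in $\PO$ and $\AEQ(\struct{N})$ is in $\coNP$.
The latter problem is also $\coNP$-hard.
Given a circuit of \textsc{nand} gates, quantify universally over its inputs and existentially over its gates, and require the output to be $1$.
Since the EP may read an input $2$ as $0$, this sentence is true exactly if the circuit is a tautology.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
Let $M$ simulate $T$ in green states and, if $T$ halts, stay in a red state forever.
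Let $M'$ be $M$ with the colours exchanged.
Put $\struct{B}=\struct{N}_M$ and $\struct{B}'=\struct{N}_{M'}$.
The two items follow from Theorem~\ref{thm:brake} and Example~\ref{ex:nand}.
If $\PO\neq\NP$, they reduce the complement of the halting problem both to the set of tractable templates and to its complement.
\end{proof}

For the remaining theorems, we let the machine carry out Ladner's delayed diagonalisation~\cite{ladner}, in a form close to that of Sch\"oning~\cite{schoening}.

\begin{lemma}\label{lem:diagonal}
Let $\struct{A}_0,\struct{A}_1$ be structures, and put $Q_i=\AEQ(\struct{A}_i)$.
Let $L_0,L_1$ be decidable problems with
\[
Q_1\not\leq L_0\qquad\text{and}\qquad L_1\not\leq Q_0\wedge\Base(\struct{A}_1).
\]
Then there is a structure $\struct{B}$, which has constants if $\struct{A}_0$ and $\struct{A}_1$ do, such that:
\begin{enumerate}
\item\label{it:between} $Q_0\leq\AEQ(\struct{B})$ and $\QCSP(\struct{B})\leq Q_0\wedge Q_1$;
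\item\label{it:strict} $\AEQ(\struct{B})\not\leq L_0$ and $L_1\not\leq\QCSP(\struct{B})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G$ be a machine with only green states.
For any machine $M$, put $\struct{B}(M)=(\struct{A}_0)_G\otimes(\struct{A}_1)_M$.
By Theorem~\ref{thm:brake} and~\eqref{eq:product}, this structure satisfies~\eqref{it:between}.
Let $f_1,f_2,\dots$ be an effective list of the polynomial-time computable functions.

By the recursion theorem~\cite[Section~6.1]{sipser}, a machine can begin by writing down its own description, including the colours of its states.
Let $M$ do so, compute $\struct{B}=\struct{B}(M)$, and then run the following two searches for $e=1,2,\dots$ in turn.
\begin{itemize}
\item Using only green states, search for an input on which $f_e$ fails to be a reduction from $\AEQ(\struct{B})$ to $L_0$.
\item Using only red states, search for an input on which $f_e$ fails to be a reduction from $L_1$ to $\QCSP(\struct{B})$.
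\end{itemize}
All problems involved are decidable, so each candidate input is checked in finite time.
If a search of the first kind never ends, then $M$ is eventually green and $f_e$ is a reduction.
This gives $Q_1\leq\AEQ(\struct{B})\leq L_0$, a contradiction.
If a search of the second kind never ends, then $M$ is eventually red, and $L_1\leq\QCSP(\struct{B})\leq Q_0\wedge\Base(\struct{A}_1)$, again a contradiction.
So all searches succeed, which proves~\eqref{it:strict}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Put $Q_i=\AEQ(\struct{A}_i)$.
We first check that $\Base(\struct{A}_1)\leq Q_0$, using Lemma~\ref{lem:base}.
If $Q_0$ is $\NP$-hard, this holds because $\Base(\struct{A}_1)\in\NP$.
Otherwise $Q_1$ is not $\NP$-hard, so its restriction $\Base(\struct{A}_1)$ is in $\PO$, and $Q_0$ has both true and false instances.
Merging instances now gives $Q_0\wedge\Base(\struct{A}_1)\leq Q_0$ and $Q_0\wedge Q_1\leq Q_1$.
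Apply Lemma~\ref{lem:diagonal} with $L_0=Q_0$ and $L_1=Q_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\struct{A}_0$ be a one-element structure with its constant, and let $\struct{A}_1=\struct{N}$.
Then $Q_0$ and $\Base(\struct{A}_1)$ are in $\PO$, while $Q_1$ is $\coNP$-complete.
As $\PO\neq\NP$, Lemma~\ref{lem:diagonal} applies with $L_0=Q_0$ and $L_1=Q_1$.
Let $\struct{B}$ be the resulting structure.
Every problem $Q$ with $\AEQ(\struct{B})\leq Q\leq\QCSP(\struct{B})$ is in $\coNP$, not in $\PO$, and not $\coNP$-hard.
If $Q$ were $\NP$-hard, then $\NP=\coNP$, and $Q$ would be $\coNP$-hard after all.
This covers all quantifier prefixes containing $\forall\exists$.

Repeated application of Theorem~\ref{thm:density} gives a chain of order type $(\mathbb{Q};<)$ of problems $\AEQ(\struct{A})$ strictly between $Q_0$ and $\AEQ(\struct{B})$, where each $\struct{A}$ has constants.
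By Theorem~\ref{thm:brake}, $\AEQ(\struct{A})$ is equivalent to $\QCSP(\struct{A}_G)$ for a machine $G$ with only green states.
\end{proof}

\section{Dichotomies for QCSPs inside \texorpdfstring{$\PiTwo$}{Pi2P}}\label{sect:six}

The positive part of Theorem~\ref{thm:six} is a short consequence of the result that underlies Theorem~\ref{thm:gap}.

\begin{theorem}[cf.~Theorem~3 in~\cite{zhukQCSP}]\label{thm:fewplays}
Let $\struct{A}$ be a finite structure such that $\QCSP(\struct{A})$ is not $\PSPACE$-hard.
Then there is a polynomial $p$ such that, for every false sentence $\exists y_0\forall x_1\exists y_1\cdots\forall x_n\exists y_n\,\phi$, the UP wins on some $P\subseteq A^n$ with $|P|\leq p(n)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:six}]
For (D4), suppose that $\QCSP(\struct{A})$ is not $\NP$-hard.
Then it is not $\PSPACE$-hard, and $\Base(\struct{A})$ is in $\PO$ by Lemma~\ref{lem:base}.
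Given a sentence $\Phi$, add unused variables so that its prefix has the form in Theorem~\ref{thm:fewplays}.
By that theorem and Lemma~\ref{lem:unfold}, $\Phi$ is false if and only if $\Phi_P$ is false for some $P$ of size at most $p(n)$.
Such a set can be guessed and verified in polynomial time.
Hence $\QCSP(\struct{A})\in\coNP$.

For each of the other five statements, the collapse in question puts all of $\PiTwo$ into the class named as an upper bound.
The statement then follows from Theorem~\ref{thm:gap}.

Conversely, if $\PO\neq\NP$, then (D6) fails by Theorem~\ref{thm:main}.
Now let $\mathcal{C}$ be one of $\ThTwo$, $\DP$, and $\NP$, and suppose that $\mathcal{C}\neq\PiTwo$.
This implies $\NP\neq\coNP$, and for $\mathcal{C}=\NP$ it is equivalent to it.
Let $\struct{A}_1$ be the Boolean template for 3-CNF with constants, so that $Q_1$ is $\PiTwo$-complete~\cite{stockmeyer}.
Let $\struct{A}_0$ be a triangle plus an isolated vertex, with constants.
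After the elimination of equalities, any atom containing a universal variable makes a sentence false in $\struct{A}_0$, so $Q_0$ is $\NP$-complete.
Let $L_0$ be $\mathcal{C}$-complete and let $L_1$ be $\coNP$-complete.
Since $Q_0\wedge\Base(\struct{A}_1)\in\NP$, Lemma~\ref{lem:diagonal} applies.

We obtain a structure $\struct{B}$ with constants such that $\QCSP(\struct{B})$ is $\NP$-hard, not in $\mathcal{C}$, and not $\coNP$-hard.
Being $\NP$-hard, it is not in $\coNP$.
Not being $\coNP$-hard, it is not hard for any of $\DP$, $\ThTwo$, and $\PiTwo$.
This refutes (D1) for $\mathcal{C}=\ThTwo$, (D2) for $\mathcal{C}=\DP$, and both (D3) and (D5) for $\mathcal{C}=\NP$.
\end{proof}

\section{Conclusion and outlook}

We showed that, unless $\PO=\NP$, finite-domain QCSPs admit neither a finite list of complexities nor an effective criterion for tractability.
Both conclusions hold with constants and with a single quantifier alternation.
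They come from the QCSP brake, which lets a machine move a template between the complexity of a $\forall\exists$-QCSP and that of its base problem.

We have not addressed the questions of Guzm\'an-Pro and Rydval~\cite{source} on representing QCSPs as $\omega$-categorical CSPs, but our results bear on them in two ways.
If $\PO\neq\NP$, such a representation must cover a dense family of degrees, already for the prefix $\forall\exists$.
On the other hand, by (D4), any $\NP$-intermediate problem obtained from a finite-domain QCSP by a many-one equivalence lies in $\NP\cap\coNP$.
Our construction gives no examples there.

\medskip
\noindent\textbf{Question 1:} Assuming $\PO\neq\NP\cap\coNP$, is there a finite structure whose QCSP is in $\NP\cap\coNP$ but not in $\PO$?
\medskip

Theorem~\ref{thm:density} is stated for endpoints with the prefix $\forall\exists$.
It would extend to all QCSPs in $\PiTwo$ given a positive answer to the following question, which is a weakening of~\cite[Question~7]{zhukQCSP}.

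\medskip
\noindent\textbf{Question 2:} Is every finite-domain QCSP in $\PiTwo$ polynomial-time equivalent to $\AEQ(\struct{A})$ for some finite structure $\struct{A}$?
\medskip

Finally, our templates are very large, whereas three-element templates with constants have only four possible complexities~\cite{monsters}.

\medskip
\noindent\textbf{Question 3:} Assuming $\PO\neq\NP$, what is the least domain size of a template with a $\coNP$-intermediate QCSP?

\end{document}
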